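\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\s}{\sigma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[Whitney towers and almost embeddings in $\R^4$]
{Whitney towers, the Goodwillie--Weiss obstructions, and almost embeddings of $2$-complexes in $\R^4$}
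\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arone and Krushkal defined two sequences of obstructions to embedding a finite $2$-complex in $\R^4$, one from a tower built out of configuration spaces and one from Whitney towers. They identified the first terms beyond van Kampen's obstruction, and conjectured that all the terms agree. We prove this conjecture, together with a converse that produces Whitney towers from maps of configuration spaces. We then show that the obstructions are complete for almost embeddings: a $2$-complex almost embeds in $\R^4$ if and only if every stage of the tower is non-empty. No fixed number of stages suffices. Finally, we reduce Hilbert's tenth problem over $\Q$ to almost embeddability of $2$-complexes in $\R^4$. By the recent negative solution of that problem, almost embeddability is undecidable.
\end{abstract}

\maketitle

\section{Introduction}

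Let $K$ be a finite simplicial complex of dimension $2$. A map $K\to\R^4$ is an \emph{almost embedding} if non-adjacent simplices, that is, simplices with no common vertex, have disjoint images. For $m$-complexes in $\R^{2m}$ with $m\ne2$, van Kampen's obstruction \cite{vK} decides both embeddability and almost embeddability. For $m=2$ it decides neither \cite{FKT,AMSW}. The purpose of this paper is to compare the higher obstructions of Arone and Krushkal \cite{AK} with each other, and to determine exactly what they detect.

Write $C(X,n)$ for the space of $n$ distinct ordered points in $X$. The homotopy-theoretic obstructions of \cite{AK} come from a simplified Goodwillie--Weiss tower
\[
\cdots\longrightarrow T_n(K)\longrightarrow T_{n-1}(K)\longrightarrow\cdots\longrightarrow T_1(K)\simeq *.
\]
Here $T_n(K)=T_n\operatorname{Emb}(K,\R^4)$ is the space of derived natural transformations $C(K,-)\to C(\R^4,-)$ over the category of sets with at most $n$ elements and injections. A point $x\in T_{n-1}(K)$ lifts to $T_n(K)$ if and only if a class
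\[
\cO_n(K,x)\in H^{2n}_{\Sigma_n}(C(K,n);\Pi_n)
\]
vanishes, where $\Pi_n\cong\Z^{(n-2)!}$ is a certain homotopy group. The geometric obstructions count the unpaired intersections in a Whitney tower $W$ of order $n-2$ on $K$. They are classes
\[
\cW_n(K,W)\in H^{2n}_{\Sigma_n}(C_s(K,n);\cT_{n-2}),
\]
where $C_s(K,n)$ is the union of the products of pairwise non-adjacent simplices and $\cT_{n-2}$ is a group of trees. Denote the inclusion $C_s(K,n)\subset C(K,n)$ by $i$.

\subsection{Equality of the obstructions}

The main comparison theorem of \cite{AK}, Theorem 4.1 there, states that $\cW_3=i^*\cO_3$. The analogue for all $n$ is conjectured in \cite[Section 8.1]{AK}. We prove it, and show also that no information is lost in applying $i^*$.

\begin{theorem}\label{thm:equal}
For each $n\ge2$ there is a $\Sigma_n$-equivariant isomorphism $\theta_n\colon\cT_{n-2}\to\Pi_n$ with the following property. A Whitney tower $W$ of order $n-2$ on $K$ gives rise to a point $x_W\in T_{n-1}(K)$, and
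\[
i^*\cO_n(K,x_W)=\theta_n\,\cW_n(K,W).
\]
Moreover, $i^*$ is an isomorphism in degree $2n$.
\end{theorem}

The construction of $x_W$ involves auxiliary choices, and the formula holds for all of them. There is also a converse.

\begin{theorem}\label{thm:converse}
For each $n\ge2$ and each $x\in T_{n-1}(K)$ there is a Whitney tower $W$ of order $n-2$ on $K$ such that $i^*\cO_n(K,x)=\theta_n\,\cW_n(K,W)$.
\end{theorem}

Thus the two theories are defined for the same complexes and have the same sets of values.

\subsection{Completeness for almost embeddings}

It is asked in \cite[Section 8.4]{AK} whether the vanishing of all the obstructions implies that $K$ almost embeds. The answer is yes.

\begin{theorem}\label{thm:complete}
Let $N$ be the largest number of pairwise non-adjacent triangles of $K$. The following are equivalent.
\begin{enumerate}
\item $K$ almost embeds in $\R^4$.
\item $T_n(K)\neq\emptyset$ for all $n$.
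\item $T_N(K)\neq\emptyset$.
\item There is a Whitney tower of order $N-1$ on $K$.
\item For each $\varepsilon>0$ there is a map $K\to\R^4$ whose point preimages have diameter less than $\varepsilon$.
\end{enumerate}
In particular, almost embeddability of $K$ in $\R^4$ does not depend on the triangulation.
\end{theorem}

\begin{remark}
One cannot replace almost embeddings by PL embeddings in (1), because some $2$-complexes almost embed in $\R^4$ without PL embedding there \cite{SSS}. That configuration spaces cannot decide embeddability was already noted in \cite{Kr}.
\end{remark}

\subsection{Examples and undecidability}

The examples in \cite[Section 6]{AK} concern $\cO_3$. Our next result shows that every later obstruction is needed as well, in line with the expectation in \cite[Remark 6.1]{AK}.

\begin{theorem}\label{thm:examples}
For each $n\ge3$ there is a $2$-complex $K$ with $T_{n-1}(K)\ne\emptyset$ and $T_n(K)=\emptyset$.
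\end{theorem}

For a given $K$ only finitely many obstructions appear in Theorem \ref{thm:complete}. This does not yield an algorithm, since each of them depends on the choices made at the earlier stages.

\begin{theorem}\label{thm:hilbert}
There is an algorithm which assigns to a polynomial $F\in\Z[x_1,\dots,x_r]$ a finite simplicial $2$-complex $K_F$ such that $K_F$ almost embeds in $\R^4$ if $F$ has a rational zero, and $T_3(K_F)=\emptyset$ if it does not.
\end{theorem}

The main theorem of the recent preprint \cite{OA} states that no algorithm decides whether a polynomial with integer coefficients has a rational zero. We use it only for the following consequence.

\begin{corollary}\label{cor:undecidable}
No algorithm decides whether a finite simplicial $2$-complex almost embeds in $\R^4$.
\end{corollary}

This problem was known to be NP-hard, by work of Skopenkov and Tancer \cite{SkT}. Filakovsk\'y, Wagner and Zhechev \cite{FWZ} proposed encoding Diophantine equations in embedding problems in higher dimensions. A difficulty with such encodings, pointed out in \cite{Sk,KS}, is that certain linking numbers are only known to be odd, rather than $\pm1$. It is the reason that $\Q$ appears here. We do not settle the decidability of PL embeddability in $\R^4$.

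\subsection{Outline of the paper}

Section \ref{sec:obstructions} sets up a concrete model of the tower, compares it with its simplicial version, and recalls Whitney towers. Section \ref{sec:local} solves the local problem: for disks in a $4$-ball, the obstruction is given by the Milnor invariants of the boundary link. This is a four-dimensional counterpart of Koschorke's description of Milnor invariants by maps to configuration spaces \cite{Ko}, and like his it rests on geometric Hopf invariants \cite{BS}. Kosanovi\'c \cite{Kos} proved a related comparison between gropes and the Taylor tower for knots. Theorem \ref{thm:equal} is deduced in Section \ref{sec:comparison} by splitting Whitney towers, following the localization strategy of \cite{AK}. In Section \ref{sec:realization} we put points of the tower in a normal form described by a spatial graph, and prove Theorems \ref{thm:converse} and \ref{thm:complete}. Section \ref{sec:examples} proves Theorems \ref{thm:examples} and \ref{thm:hilbert}, using complexes of the type introduced by Freedman, Krushkal and Teichner \cite{FKT}. Two open questions are stated in Section \ref{sec:questions}.

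\section{The cohomological and geometric obstructions}\label{sec:obstructions}

\begin{convention}
In Sections \ref{sec:obstructions}--\ref{sec:comparison}, $K$ may be any finite $2$-dimensional CW complex whose $2$-cells are attached along edge paths. Two cells are \emph{adjacent} if their closures meet, and $C_s(K,n)$ is the union of the products of pairwise non-adjacent cells. The $2$-cells are oriented.
\end{convention}

\subsection{A model for the tower}

For a finite set $S$, let $E(S)$ be the space of families of maps $\phi_i\colon[0,1]^S\to\R^4$, $i\in S$, such that $\phi_i(t)$ does not depend on $t_i$, and
\[
\phi_i(t)\ne\phi_j(t)\qquad\text{whenever } i\neq j \text{ and } t_i=t_j=1 .
\]
For $T\subset S$ the restriction $E(S)\to E(T)$ discards $\phi_j$ and sets $t_j=0$ for $j\notin T$. Put $M(S)=\lim_{T\subsetneq S}E(T)$. We write $E(n)$, $M(n)$ when $S=\{1,\dots,n\}$.

\begin{lemma}\label{lem:model}
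The inclusion $C(\R^4,S)\to E(S)$ of the constant families is a homotopy equivalence, and $E(S)\to M(S)$ is a Serre fibration.
\end{lemma}

\begin{proof}
Replacing $t$ by $(1-s)t+s\mathbf 1$, where $\mathbf 1=(1,\dots,1)$, is a deformation retraction onto the constant families. For the second claim, let $c_T\subset[0,1]^S$ be the face on which $t_i=1$ for all $i\in T$. A point of $E(S)$ is a collection of maps $c_T\to C(\R^4,T)$, $\emptyset\ne T\subset S$, compatible with forgetting points. Its image in $M(S)$ records their restrictions to the facets $c_T\cap\{t_j=0\}$, $j\notin T$. The other facets of $c_T$ are the faces $c_{T\cup j}$. Hence a homotopy in $M(S)$ can be lifted by decreasing induction on $|T|$, using the homotopy extension property of $(c_T,\partial c_T)$.
\end{proof}

Thus $E$ is a Reedy fibrant replacement of $C(\R^4,-)$, and $M(S)$ is the homotopy limit of the spaces $C(\R^4,T)$, $T\subsetneq S$. Each $C(K,n)$ is a free $\Sigma_n$-CW complex. By induction using the pullback square in \cite[Proposition 7.8]{AK}, we may therefore take $T_n(K)$ to be the space of strictly natural families of maps
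\[
x_S\colon C(K,S)\longrightarrow E(S),\qquad |S|\le n .
\]
The map $T_n(K)\to T_{n-1}(K)$ is then a Serre fibration. A point $x\in T_{n-1}(K)$ determines an equivariant map $C(K,n)\to M(n)$, and the points above $x$ are its equivariant lifts to $E(n)$.

For $n\ge2$ the space $M(n)$ is simply connected, the fiber $F_n$ of $E(n)\to M(n)$ is $(2n-2)$-connected, and
\begin{equation}\label{eq:Pi}
\Pi_n:=\pi_{2n-1}(F_n)\cong\Z^{(n-2)!};
\end{equation}
see \cite[Section 7]{AK}. By definition, $\cO_n(K,x)$ is the primary obstruction to an equivariant lift.

\subsection{The simplicial tower}

Define $T^s_n(K)$ in the same way, using $C_s(K,-)$. The obstruction to lifting the restriction of $x$ is $i^*\cO_n(K,x)$.

\begin{proposition}\label{prop:simplicial}
For every $\Sigma_n$-module $A$ and $q\ge2n$ we have $H^q_{\Sigma_n}(C(K,n),C_s(K,n);A)=0$. Consequently $i^*$ is an isomorphism in degree $2n$, and the restriction $T_n(K)\to T_n^s(K)$ is surjective.
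\end{proposition}

\begin{proof}
Choose a locally finite triangulation of $Z=C(K,n)/\Sigma_n$ in which the images of $C_s(K,n)$ and of the $(2n-1)$-skeleton of $K^n$ are subcomplexes. Only $q=2n$ needs an argument.

Let $c$ be an open $2n$-cell of $K^n$ which is not in $C_s(K,n)$, and let $U\subset Z$ be the image of $c\cap C(K,n)$. The diagonals have codimension at least $2$ in $c$, so $U$ is a connected $2n$-manifold, open in $Z$. The closure of $c$ meets a diagonal, so the closure of $U$ is not compact, and $U$ contains infinitely many open $2n$-simplices. Each of them can be joined to infinity by a ray in the dual graph of $U$, and these rays can be chosen to form a locally finite family. A cochain supported on one simplex is the coboundary of a cochain supported on the faces crossed by its ray. Summing over all simplices and all $U$, we see that every relative $2n$-cochain is a relative coboundary.

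The claim about $i^*$ follows from the exact sequence of the pair. To extend a point of $T_n^s(K)$, extend it from $C_s(K,k)$ to $C(K,k)$ for $k=2,\dots,n$ in turn. The obstructions lie in the groups $H^{q+1}_{\Sigma_k}(C(K,k),C_s(K,k);\pi_qF_k)$ with $q\ge2k-1$, which are zero.
\end{proof}

\subsection{Whitney towers}

We use the terminology of \cite{ST1,ST2}. Let $f\colon K\to\R^4$ be a general position map, so that its only singularities are finitely many transverse double points of the open $2$-cells. A Whitney tower on $K$ consists of such a map and a finite iterated collection of framed Whitney disks on the $2$-cells, in general position and with disjointly embedded boundaries. Each unpaired intersection point $p$ has a sign $\epsilon(p)$ and a vertex-oriented unitrivalent tree $t_p$, whose leaves are labeled by $2$-cells. The order of $p$ is the number of leaves minus two.

\begin{definition}
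A Whitney tower on $K$ has \emph{order $n-2$} if every unpaired point whose labels are pairwise non-adjacent has order at least $n-2$.
\end{definition}

Each set of pairwise non-adjacent $2$-cells then carries a non-repeating Whitney tower of order $n-2$. This is the situation of \cite[Section 3.5]{AK}, with the understanding, as in the case $n=3$ there, that a Whitney disk is shared by all the sets containing its labels.

Let $\cT_{n-2}$ be the abelian group generated by vertex-oriented unitrivalent trees with leaves labeled bijectively by $1,\dots,n$, modulo the AS and IHX relations. The class $\cW_n(K,W)$ is represented by the cocycle
\begin{equation}\label{eq:w}
w_n(\s_1\times\dots\times\s_n)=\sum_p\epsilon(p)\,t_p\in\cT_{n-2},
\end{equation}
where $p$ runs over the unpaired points whose leaves are labeled bijectively by $\s_1,\dots,\s_n$.

\section{The local problem: fillings of links}\label{sec:local}

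Balls in $\R^4$ are smooth, possibly with corners, and carry the ambient orientation. A closed half-space also counts as a ball; since all our data are compact, it can be replaced by a large cube.

\subsection{Link homotopy}

A link is \emph{homotopically trivial} if it is link homotopic to the unlink, and \emph{almost trivial} if all its proper sublinks are. Its components need not be embedded. Let $n=k+1\ge2$. For a word $w$ in the meridians $m_1,\dots,m_k$ of the $k$-component unlink, let $L_w$ be this unlink together with an $n$-th component representing $w$. We need two known results.

\smallskip
\noindent{\bf (M)} (Milnor \cite{Mi}.) An almost trivial $n$-component link is determined up to link homotopy by the vector $\mu(L)\in\Z^{(n-2)!}$ of invariants $\bar\mu(\pi(1),\dots,\pi(k),n)$, where $\pi\in\Sigma_k$ and $\pi(k)=k$. If
\begin{equation}\label{eq:word}
w=\prod_{\pi(k)=k}\,[m_{\pi(1)},[m_{\pi(2)},\dots,[m_{\pi(k-1)},m_k]\dots]]^{a_\pi},
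\end{equation}
then $L_w$ is almost trivial and $\mu(L_w)=(a_\pi)$. Here $a_\pi$ is also the coefficient of $X_{\pi(1)}\cdots X_{\pi(k)}$ in the Magnus expansion of $w$, defined by $m_i\mapsto1+X_i$.

\smallskip
\noindent{\bf (ST)} (Schneiderman--Teichner \cite{ST2}.) A smooth $n$-component link is almost trivial if and only if it bounds disks in the $4$-ball carrying a non-repeating Whitney tower of order $n-2$. The sum \eqref{eq:w} for any such tower corresponds to $\mu(L)$ under a fixed isomorphism $\cT_{n-2}\cong\Z^{(n-2)!}$. We denote this sum by $\lambda(L)$.

\subsection{Fillings}

Let $B$ be a ball, let $D_i$, $i\in I$, be finitely many oriented disks, and let $L$ be a collection of loops $\ell_i\colon\partial D_i\to\partial B$. Let $\cS$ be a family of subsets of $I$, closed under taking subsets, such that $\ell_i$ and $\ell_j$ are disjoint whenever $i\neq j$ and $\{i,j\}\in\cS$. For $S\in\cS$ write $L_S$ for the corresponding link, and $D^S=\prod_{i\in S}D_i$.

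\begin{definition}
A \emph{filling} of $L$ on $\cS$ is a collection of maps $\xi^S\colon D^S\to E(S)$, $S\in\cS$, whose components $\xi_i^S(x,t)$ satisfy the following conditions.
\begin{enumerate}
\item[(F1)] If $x_i\in\partial D_i$ then $\xi_i^S(x,t)=\ell_i(x_i)$. Otherwise $\xi^S_i(x,t)\in\Int B$.
\item[(F2)] If $t_j=0$ or $x_j\in\partial D_j$, then $\xi_i^S(x,t)=\xi_i^{S\setminus j}(x,t)$ for all $i\ne j$, where $x_j$ and $t_j$ are omitted on the right.
\end{enumerate}
\end{definition}

For example, disjoint disks bounded by $L$ give a filling which is constant in $t$.

A filling $\xi$ on the proper subsets of $S$ determines a map $D^S\to M(S)$. Conditions (F1) and (F2) also prescribe a lift of this map to $E(S)$ over the sphere $\partial D^S$. If $S=\{1,\dots,n\}$ and $n\ge2$, we denote the obstruction to extending this lift over $D^S$ by
\[
o(\xi)\in\Pi_n .
\]
Any two orientation-preserving embeddings of a ball in $\R^4$ are isotopic, so $o(\xi)$ does not depend on the position of $B$.

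\begin{lemma}\label{lem:push}
Every lift $D^S\to E(S)$ extending the prescribed one is homotopic, through such lifts, to one that extends the filling to $S$. If two extensions of the filling are homotopic as lifts relative to $\partial D^S$, they are homotopic as fillings. A homotopy of a filling on the proper subsets of $S$ extends to $S$, starting from any given extension.
\end{lemma}

\begin{proof}
Define $E_B$ and $M_B$ using $B$ in place of $\R^4$. Lemma \ref{lem:model} holds for them with the same proof. The inclusions $C(B,T)\subset C(\R^4,T)$ are homotopy equivalences, so the fibers of $E_B(S)\to M_B(S)$ include into those of $E(S)\to M(S)$ by weak equivalences. Hence the required lifts and homotopies exist with values in $B$.

It remains to arrange the second half of (F1). Push $\xi_i^S(x,t)$ into $\Int B$ by the amount $\varepsilon\rho(x)\prod_{j\ne i}t_j$, where $\rho\ge0$ vanishes exactly on $\partial D^S$. For a homotopy, include a further factor vanishing exactly at the prescribed ends. Prescribed values do not move, and all others become interior. By compactness the inequalities defining $E(S)$ persist for small $\varepsilon$.
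\end{proof}

In particular, $\xi$ extends to $S$ if and only if $o(\xi)=0$.

\subsection{Gluing}

Suppose that a map $f\colon K\to\R^4$ and disjoint balls $B_1,\dots,B_r$ satisfy the following conditions.
\begin{enumerate}
\item[(G1)] $f^{-1}(B_a)$ is a finite disjoint union of closed disks in the open $2$-cells, and $f^{-1}(\partial B_a)$ is the union of their boundaries.
\item[(G2)] The images of non-adjacent closed cells meet only in the interiors of the balls.
\end{enumerate}
A set of disks belonging to one ball is \emph{admissible} if they lie in pairwise non-adjacent cells. An \emph{$n$-filling} of the ball is a filling of its boundary loops on the admissible sets with at most $n$ elements. An ordered admissible set of $n$ disks defines a \emph{box} $D_1\times\dots\times D_n$ in the interior of a $2n$-cell of $C_s(K,n)$.

Suppose each $B_a$ has an $(n-1)$-filling $\xi_a$. For $x\in C_s(K,S)$ let $S_a=\{j: f(x_j)\in\Int B_a\}$, which we identify with an admissible set of disks. Put
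\begin{equation}\label{eq:glue}
\Phi_{S,i}(x,t)=
\begin{cases}
\xi^{S_a}_{a,i}\bigl(x|_{S_a},t|_{S_a}\bigr)&\text{if } i\in S_a,\\
f(x_i)&\text{if $i$ lies in no } S_a .
\end{cases}
\end{equation}

\begin{lemma}\label{lem:glue}
Formula \eqref{eq:glue} defines a point $\Phi\in T_{n-1}^s(K)$. For $|S|=n$ it defines an equivariant lift $\Phi_n$ to $E(n)$ on the complement of the open boxes. The obstruction to lifting $\Phi$ to $T_n^s(K)$ is represented by the cocycle whose value on a $2n$-cell is the sum of the obstructions $o$ of the boxes in that cell.
\end{lemma}

\begin{proof}
The formula is continuous and natural in $S$ by (F1) and (F2). Let $t_i=t_j=1$. If $i,j$ lie in the same $S_a$, the two values differ because $\xi_a$ takes values in $E$. If neither lies in any $S_a$, they differ by (G2). In the remaining cases one value is in the interior of a ball and the other is not in the interior of that ball. For $|S|=n$ the formula is undefined only when $S=S_a$ for some $a$, that is, in the open boxes. On the boundary of a box it is the lift prescribed by the filling. The last claim is now the additivity of the obstruction.
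\end{proof}

We will also apply this when $K$ is a disjoint union of disks, mapped properly to a ball that contains all the $B_a$ in its interior. Then \eqref{eq:glue} is a filling of the outer boundary loops.

\subsection{The obstruction of a link}

\begin{theorem}\label{thm:local}
For each $n\ge2$ there is a $\Sigma_n$-equivariant isomorphism $\theta_n\colon\cT_{n-2}\to\Pi_n$ such that the following holds. An $n$-component link $L$ has a filling on the proper subsets of $\{1,\dots,n\}$ if and only if it is almost trivial, and every such filling satisfies $o(\xi)=\theta_n\lambda(L)$.
\end{theorem}

\begin{corollary}\label{cor:local}
A filling on $\cS$ exists if and only if $L_S$ is homotopically trivial for all $S\in\cS$. In that case every filling on a subfamily extends to $\cS$.
\end{corollary}

The corollary follows by treating the sets in order of size, since an almost trivial link is homotopically trivial exactly when $\lambda=0$.

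\begin{proof}[Proof of Theorem \ref{thm:local}]
By induction on $n$, the corollary holds for sets with fewer than $n$ elements. This gives the first assertion. We compute $o(\xi)$ in four steps.

\smallskip
{\bf Step 1: independence of the filling.}
Attach to $B$ an outer collar containing the track of a link homotopy from $L$ to $L'$. By Lemma \ref{lem:glue}, a filling of $L$ gives a filling of $L'$ with the same obstruction. So we may assume that $L$ is smoothly embedded.

Let $\xi,\xi'$ be two fillings of $L$. List the non-empty proper subsets in order of size, and suppose that $\xi$ and $\xi'$ agree on those preceding $T$. We will make them agree on $T$ as well, without changing their obstructions. Attach the product collar $L\times[0,1]$ to both. The resulting maps on $D^T$ are lifts of the same map and agree on the boundary, so they differ by an element $\alpha\in\pi_{2|T|}(F_{|T|})$.

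Choose a ball $B'$ in the collar which meets each annulus indexed by $T$ in one disk, and misses the other annuli. These disjoint disks give a filling of $B'$ on all subsets of $T$. Change it on the set $T$ alone, by the element $\alpha$, and glue it in together with $\xi$. This changes nothing on the sets not containing $T$. It does not change the obstruction, by Lemma \ref{lem:glue}, because $B'$ contains fewer than $n$ disks. On $T$ the new filling is homotopic to the collared $\xi'$. By Lemma \ref{lem:push} this homotopy extends to the later sets, and a homotopy preserves the obstruction.

After finitely many such moves the fillings coincide. Hence $o(\xi)$ depends only on the link homotopy class of $L$; call it $o(L)$. By (M) it suffices to compute it for $L_w$ with $w$ as in \eqref{eq:word}.

\smallskip
{\bf Step 2: a filling of $L_w$.}
Let $B=\R^3\times[0,\infty)$ and $k=n-1$. Take disjoint flat round disks $\Delta_1,\dots,\Delta_k\subset\R^3$, and let $D_i\subset B$ be the hemisphere over $\Delta_i$. Let $\ell_n$ be a loop in $\R^3\setminus\bigcup\partial\Delta_i$, based at a point $*$ outside the $\Delta_i$, whose transverse crossings with the $\Delta_i$ spell $w$.

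For $T\subset\{1,\dots,k\}$ the space $Y_T=B\setminus\bigcup_{i\in T}D_i$ is homotopy equivalent to a wedge of circles $m_i$, $i\in T$. If $T$ is proper then $\ell_n$ is null-homotopic in $Y_T$, because $w$ becomes trivial when any generator is killed. Let $A\subset[0,1]^k$ be the union of the facets $t_i=0$. There is a map $y\colon D_n\times A\to B$ with
\[
y(z,t)=\ell_n(z)\ \text{ for } z\in\partial D_n,\qquad y(z,t)\notin D_i\ \text{ when } t_i=1.
\]
Indeed, over a face of $A$ we need a map to $Y_T$, where $T$ is the proper set of coordinates equal to $1$ on that face. Over vertices use null-homotopies, and over higher faces use asphericity. After raising $y$ slightly, its values at interior points $z$ lie in $\Int B$. The image of $y$ is then compact and misses $\partial D_i$, so there is a function $\rho_i\colon D_i\to[0,1]$ equal to $0$ on $\partial D_i$ and to $1$ on $D_i\cap\operatorname{im}y$.

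For proper $S\subset\{1,\dots,n\}$ define
\[
\xi_i^S(x,t)=x_i\quad(i\le k),\qquad \xi^S_n(x,t)=y(x_n,t'),
\]
where $t'_i=t_i\rho_i(x_i)$ for $i\in S$, and $t_i'=0$ for $i\notin S$. If $t_i=1$, then either $t_i'=1$ or $x_i\notin\operatorname{im}y$, and in both cases $\xi_n^S\ne x_i$. So $\xi$ is a filling.

Put $D=D_1\times\dots\times D_k\subset C(\R^4,k)$, and let $X\subset C(\R^4,n)$ be its preimage under forgetting the last point. This forgetful map is a fiber bundle with a section, and $D$ is contractible. Hence $\pi_*X$ is the kernel of $\pi_*C(\R^4,n)\to\pi_*C(\R^4,k)$, and the inclusion $F_n\subset E(n)$ induces a homomorphism $\Pi_n\to\pi_{2k+1}X$. It takes $o(\xi)$ to the class of the prescribed lift, evaluated at $t=\mathbf 1$. That is a map
\[
\partial(D\times D_n)\longrightarrow X,\qquad (x,z)\longmapsto(x,b(x,z)),
\]
where $b$ takes values in $B$, and $b(x,z)=\ell_n(z)$ for $z\in\partial D_n$.

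\smallskip
{\bf Step 3: Hopf invariants.}
Let $\Omega$ be the space of pairs $(x,\omega)$, where $x\in D$ and $\omega$ is a loop at $*$ in $\R^4\setminus\{x_1,\dots,x_k\}$. Since $D$ is contractible, $\pi_{2k}\Omega\cong\pi_{2k+1}X$. Given $\pi\in\Sigma_k$ and a generic map $u\mapsto(x(u),\omega_u)$ from $S^{2k}$ to $\Omega$, count with signs the solutions $(u,\,0\le s_1\le\dots\le s_k\le1)$ of the conditions
\begin{equation}\label{eq:below}
\omega_u(s_j)\ \text{ lies vertically below }\ x_{\pi(j)}(u),\qquad j=1,\dots,k .
\end{equation}
These are $3k$ equations on a $3k$-manifold. The solution set is closed, since $\omega_u$ avoids the points $x_i(u)$. There are no solutions with $s_1=0$, $s_j=s_{j+1}$ or $s_k=1$, since the $\Delta_i$ are disjoint and miss $*$. The same holds during a homotopy, so the count is a homomorphism $h_\pi\colon\pi_{2k+1}X\to\Z$.

We evaluate it on the map of Step 2. Sweep out $D_n$ by based loops $c_r$, $0\le r\le1$, from the constant loop to $\partial D_n$. Up to a universal sign, the corresponding element of $\pi_{2k}\Omega$ is
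\[
\partial(D\times[0,1])\ni(x,r)\longmapsto\bigl(x,\ s\mapsto b(x,c_r(s))\bigr).
\]
If $x\in\partial D$, some $x_i$ has height $0$, and no point of $B$ is below it, so \eqref{eq:below} has no solutions. There are none for $r=0$ either. For $r=1$ the loop is $\ell_n$, and a solution is a choice of times $s_1<\dots<s_k$ at which $\ell_n$ crosses $\Delta_{\pi(1)},\dots,\Delta_{\pi(k)}$; these times determine $x$. The solution is transverse, and its sign is the product of the crossing signs, up to a sign independent of $w$. The sum of these products is the coefficient of $X_{\pi(1)}\cdots X_{\pi(k)}$ in the Magnus expansion of $w$.

\smallskip
{\bf Step 4: conclusion.}
After adjusting signs, the $h_\pi$ with $\pi(k)=k$ give a homomorphism $h\colon\Pi_n\to\Z^{(n-2)!}$ with $h(o(L))=\mu(L)$ for all almost trivial $L$. It is surjective by (M), hence an isomorphism by \eqref{eq:Pi}. Together with (ST) this gives an isomorphism $\theta_n$ with $o(L)=\theta_n\lambda(L)$. Renumbering the components changes $\lambda(L)$ by the action of $\Sigma_n$ on $\cT_{n-2}$. It changes $o(L)$ by the action on $\Pi_n$, because permuting $2$-dimensional factors preserves orientation. Every element of $\cT_{n-2}$ has the form $\lambda(L)$, so $\theta_n$ is equivariant.
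\end{proof}

\section{Comparing the obstructions}\label{sec:comparison}

\begin{proof}[Proof of Theorem \ref{thm:equal}]
We first split $W$ by finger moves, which preserves the signed trees of the unpaired points; see \cite[Lemma 3.5]{Sch} and \cite{ST1}. Afterwards the interior of each Whitney disk contains at most one unpaired point or Whitney arc. Disks containing neither are removed successively by Whitney moves, which create no intersections. What remains is a disjoint union of split subtowers, one for each unpaired point $p$. The subtower of $p$ has a ball neighborhood $B_p$ whose preimage in $K$ consists of one disk for each leaf of $t_p$. These balls contain all the double points, so (G1) and (G2) hold.

Let $t_p$ have $q$ leaves. The $q$-component link $L_p\subset\partial B_p$ bounds a non-repeating Whitney tower whose only unpaired point is $p$. By (ST) it is almost trivial, and $\lambda(L_p)=\epsilon(p)t_p$. If the set of all $q$ disks is admissible, then $q\ge n$, because $W$ has order $n-2$. Therefore every admissible sublink with fewer than $n$ components is proper, and so homotopically trivial. By Corollary \ref{cor:local} each $B_p$ has an $(n-1)$-filling. Lemma \ref{lem:glue} assembles these fillings into a point of $T^s_{n-1}(K)$, and Proposition \ref{prop:simplicial} extends it to a point $x_W\in T_{n-1}(K)$.

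By Lemma \ref{lem:glue}, $i^*\cO_n(K,x_W)$ is represented by a sum over boxes. By Theorem \ref{thm:local}, a box coming from a proper sublink of $L_p$ contributes $0$, and a box coming from all of $L_p$ contributes $\theta_n(\epsilon(p)t_p)$. The resulting cocycle is $\theta_n\circ w_n$. The statement about $i^*$ is part of Proposition \ref{prop:simplicial}.
\end{proof}

\section{From configuration spaces to almost embeddings}\label{sec:realization}

In this section $K$ is simplicial.

\subsection{A normal form}

For a vertex $v$, let $N_v\subset K$ be the set where the barycentric coordinate of $v$ is at least $2/3$. It is the cone on a graph $\Gamma_v$. Let $\Gamma$ be the union of the $\Gamma_v$ and the middle thirds of the edges of $K$. The rest of $K$ consists of one hexagon $H_\s$ in each triangle $\s$, with $\partial H_\s\subset\Gamma$. Three sides of $H_\s$ are middle thirds. The other three, its \emph{corner sides}, belong to no other hexagon.

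Embed the graphs $\Gamma_v$ in disjoint round balls in $\R^3=\R^3\times0$, and embed each $N_v$ as the cone to a point below the center of its ball. A \emph{diagram} is a tame embedding $g\colon\Gamma\to\R^3$ extending these embeddings of the $\Gamma_v$. It determines loops $g|_{\partial H_\s}$, and we call this collection $L^g$.

Extend $g$ and the embeddings of the cones to a map $f\colon K\to\R^4$ as follows. Choose $a>0$, map a collar $\partial H_\s\times[0,a]$ in each hexagon by $g\times\id$, and map the remaining disk $D_\s$ properly into $B=\R^3\times[a,\infty)$. Conditions (G1) and (G2) hold with the single ball $B$, whose boundary loops are $L^g$. So an $n$-filling $\xi$ of $B$ gives a point $\Phi(g,\xi)\in T^s_n(K)$. We regard the collars as part of the data $(g,\xi)$.

\begin{proposition}\label{prop:normal}
Every path component of $T_n^s(K)$ contains a point $\Phi(g,\xi)$. For this diagram $g$, all admissible sublinks of $L^g$ with at most $n$ components are homotopically trivial.
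\end{proposition}

\begin{proof}
The second statement follows from the first and Corollary \ref{cor:local}. We prove the first by induction. It is clear for $n=1$, since $T_1^s(K)$ is contractible. Let $n\geq 2$ and $x\in T_n^s(K)$. Write $Z=C_s(K,n)$, and let $Z^{(q)}$ be its $q$-skeleton.

\smallskip
{\bf Step 1: the difference cochain.}
By induction and path lifting, we may assume that $x$ lies over $\Phi=\Phi(g,\xi)$, for an $(n-1)$-filling $\xi$. We then have two lifts of the same map $Z\to M(n)$. One is $x_n$. The other is $\Phi_n$, defined on the complement $Z^\circ$ of the open boxes. As $F_n$ is $(2n-2)$-connected, we can deform $x_n$ through equivariant lifts until they agree on $Z^{(2n-2)}$. They then have a difference cochain
\[
d\in C^{2n-1}_{\Sigma_n}(Z;\Pi_n).
\]

Suppose that $d=0$. Each $2n$-cell contains exactly one box, so $Z^\circ$ deformation retracts equivariantly onto $Z^{(2n-1)}$, and we can deform $x_n$ to agree with $\Phi_n$ on $Z^\circ$. By Lemma \ref{lem:push}, after a further deformation the restrictions of $x_n$ to the boxes extend $\xi$ to an $n$-filling. Then $x$ has the required form.

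It remains to make $d$ zero. Up to the free action of $\Sigma_n$, a $(2n-1)$-cell of $Z$ has the form
\[
c=\s_1\times\dots\times\s_{n-1}\times e,
\]
with triangles $\s_i$ and an edge $e$. We will change $(g,\xi)$ and deform $x$ so that $d(c)$ changes by a prescribed element, while $d$ is unchanged outside the orbit of $c$.

\smallskip
{\bf Step 2: changing the diagram.}
To simplify notation, assume $a=4$. Choose a $3$-ball $Q\subset\R^3$ meeting $g(\Gamma)$ in a trivial tangle of $n$ arcs: the images of an arc $J_i$ in a corner side of each $H_{\s_i}$, and of an arc $J$ in the interior of the middle third of $e$. Such a ball is obtained by tubing together small balls around points of these sides and of this middle third. Let $w$ be a word as in \eqref{eq:word}. Define a diagram $g'$ by rerouting $J$ inside $Q$, so that it differs from the old arc by the word $w$ in the meridians of the $J_i$.

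Put $B'=Q\times[1,2]$. Define $f'\colon K\to\R^4$ by changing $f$ only on the rectangles $J\times[0,2]$ in the triangles containing $e$, and on $J$ itself. At heights in $[0,1]$ use $g'\times\id$. On every copy of $J\times[1,2]$ use one and the same singular disk in $B'$. The boundaries of the disks $J_i\times[1,2]$ and of this disk form the link $L_w$ in $\partial B'$, up to orientation conventions.

By Corollary \ref{cor:local}, this link has a filling $\eta$ on proper subsets which, on the subsets of $\{1,\dots,n-1\}$, is given by the disjoint disks $g(J_i)\times[1,2]$. Using $\eta$ for each copy of the last disk gives an $(n-1)$-filling of $B'$, since no admissible set contains two copies. Let $\Phi'$ be obtained from $f'$ by gluing in $\eta$ and $\xi$. Then $\Phi'=\Phi(g',\xi')$, where $\xi'$ is the filling of $\R^3\times[\frac12,\infty)$ glued from $\eta$ and $\xi$. Both descriptions give the same lift $\Phi'_n$ on $Z^{(2n-1)}$.

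\smallskip
{\bf Step 3: a path from $\Phi$ to $\Phi'$.}
The idea is to slide $J$ upward past $B'$. Enlarge $J$ slightly at both ends to an arc $J^+$, and choose $\beta\colon J^+\to[0,3]$ equal to $3$ on $J$ and to $0$ at the endpoints. Put $R=J^+\times[0,3]$. Let $U\subset K$ be the union of $J^+=J^+\times 0$ and the copies of $R$ in the triangles containing $e$. Both $f|_U$ and $f'|_U$ factor through maps of $R$. If $e$ lies in no triangle, we define these maps of $R$ by the same formulas.

Let $K_e$ be the subcomplex of simplices not adjacent to $e$. If a configuration in $C_s(K,S)$ has a point in $U$, all its other points lie in $K_e$. The maps $f$ and $f'$ on $R\sqcup K_e$ satisfy (G1) and (G2), with the ball $B$ and the balls $B,B'$ respectively. So \eqref{eq:glue} still makes sense when the point in $U$ is replaced by any point of $R$. For $0\le\tau\le1$, define $\Psi_\tau$ and $\Psi'_\tau$ from $\Phi$ and $\Phi'$ by the replacement
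\[
(s,h)\longmapsto\bigl(s,\max(h,\tau\beta(s))\bigr).
\]
It is the identity on the frontier of $U$, so these are paths in $T^s_{n-1}(K)$, starting at $\Phi$ and $\Phi'$. At $\tau=1$ the moved point has $s\notin J$ or $h=3$, and there $f=f'$. The other points, if they lie in $B'$, are sent by $\eta$ to their images under $f$. Hence $\Psi_1=\Psi_1'$, and the two paths together join $\Phi$ to $\Phi'$.

Now apply the same formulas on $Z^{(2n-1)}\times[0,1]$. They define lifts to $E(n)$, which agree at $\tau=1$, except where all $n$ points lie in the interior of one ball. One of the points starts in the $1$-skeleton of $K$, so it never reaches $B$. Thus the lift along $\Psi$ is defined everywhere. Along $\Psi'$ this point is in $B'$ only if it starts in $J$ and $1\le3\tau\le2$. So the lift along $\Psi'$ is defined outside the orbit of the interior of the single box
\[
\prod_{i=1}^{n-1}\bigl(J_i\times[1,2]\bigr)\times J\times[\tfrac13,\tfrac23]\ \subset\ c\times[0,1].
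\]
On the boundary of this box it is the lift prescribed by $\eta$.

\smallskip
{\bf Step 4: conclusion.}
Lift the path from $\Phi$ to $\Phi'$ to a path in $T_n^s(K)$ which starts at $x$ and agrees on $Z^{(2n-2)}$ with the lifts just constructed. Let $d'$ be the difference cochain of its endpoint and $\Phi'_n$. On a $(2n-1)$-cell, $d'-d$ is, up to sign, the obstruction to extending the constructed lift from the boundary of the cell times the parameter interval. By Step 3 this is $\pm o(\eta)$ on $c$, and zero outside the orbit of $c$. By Theorem \ref{thm:local} and (M), $o(\eta)$ takes every value in $\Pi_n$ as $w$ varies. Treating the orbits one at a time, we reach $d=0$.
\end{proof}

\subsection{Link homotopy relative to a graph}

Proposition \ref{prop:normal} makes each admissible sublink trivial separately. The next lemma trivializes them simultaneously. It concerns a version of colored link homotopy (see \cite{Fl}) in which permission to cross need not be a transitive relation. We use two facts from Habegger and Lin \cite{HL}: every link is link homotopic to the closure of a pure braid, and a string link with homotopically trivial closure is homotopically trivial.

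\begin{lemma}\label{lem:graph}
Let $\cG$ be a graph on a finite set $I$, and let $L=(\ell_i)_{i\in I}$ be loops in $\partial B$ which are disjoint whenever they are joined in $\cG$. Suppose that $L_S$ is homotopically trivial for every clique $S$ with $|S|\le n$. Then there are disks bounded by $L$, mapped properly to $B$, and disjoint balls $B_S\subset\Int B$, indexed by the cliques with $|S|>n$, such that
\begin{enumerate}
\item disks joined in $\cG$ meet only in the interiors of these balls;
\item $B_S$ meets just the disks indexed by $S$, each in one subdisk, and the boundaries of these subdisks form a smooth almost trivial link.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a homotopy of $L$ \emph{allowed} if loops joined in $\cG$ stay disjoint. It preserves the link homotopy class of $L_S$ for every clique $S$. After an allowed homotopy, $L$ is the closure of a pure braid $\beta$.

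We use the standard factorization into Brunnian braids. Place the endpoints of the strands in convex position, and let $A_{ij}$ be the generator which twists strands $i$ and $j$ along their chord. A neighborhood of the convex hull of $S\subset I$ defines a subgroup $P_S$ of the pure braid group $P_I$. Forgetting strands gives a retraction $r_S\colon P_I\to P_S$, which fixes $A_{ij}$ for $i,j\in S$ and kills the other generators. Hence $r_Sr_T=r_{S\cap T}$. List the subsets of $I$ in order of size. We claim that, in this order,
\begin{equation}\label{eq:braid}
\beta=\prod_S\beta_S,\qquad \beta_S\in P_S,\qquad r_T\beta_S=1\ \text{ unless } T\supset S .
\end{equation}
Suppose the factors preceding $S$ have been split off, leaving a braid $\gamma$ which is killed by $r_T$ for all $T$ preceding $S$. Put $\beta_S=r_S\gamma$. If $T\not\supset S$, then $r_T\beta_S=r_{T\cap S}\gamma=1$. So $\beta_S^{-1}\gamma$ is killed by $r_S$ and by the preceding $r_T$. At the end the remainder is killed by $r_I=\id$, which proves \eqref{eq:braid}.

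Suppose $S$ contains two vertices $i,j$ which are not joined. The braid $\beta_S$ lies in the kernel of $P_S\to P_{S\setminus i}$, which is free on the $A_{il}$, $l\in S\setminus i$. On this free group $r_{S\setminus j}$ kills $A_{ij}$ and fixes the other generators. As it kills $\beta_S$, this braid is a product of conjugates of $A_{ij}^{\pm1}$. So $\beta_S$ can be deleted from \eqref{eq:braid} by crossing changes between strands $i$ and $j$, which are allowed. Delete all such factors.

Next consider the cliques $S$ with $|S|\le n$, in order of size. Once the earlier factors have been deleted, $L_S$ is the closure of $\beta_S$. Hence $\beta_S$ is homotopically trivial as a string link. We delete it by a link homotopy supported near the convex hull of $S$, away from the other strands.

The disks begin with the track of all these allowed homotopies. Each remaining factor $\beta_S$ lies in its own $3$-ball $Q_S$, which meets only the strands in $S$. In the next collar of $B$, put $B_S=Q_S\times[0,1]$, with $\beta_S$ at one end and the trivial braid at the other, and use the product outside these balls. The link in $\partial B_S$ is the closure of $\beta_S$, up to orientation, so its proper sublinks are unlinks. Span it by arbitrary disks in $B_S$. What is left is an unlink, which we cap off by disjoint disks.
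\end{proof}

\subsection{Proofs of the converse and of completeness}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
By Proposition \ref{prop:normal}, the restriction of $x$ to $T_{n-1}^s(K)$ is in the component of a point $\Phi(g,\xi)$. By Lemma \ref{lem:glue} and Theorem \ref{thm:local}, the class $i^*\cO_n(K,x)$ is represented by
\[
\s_1\times\dots\times\s_n\longmapsto\theta_n\,\lambda\bigl(L^g_{\{\s_1,\dots,\s_n\}}\bigr).
\]
Apply Lemma \ref{lem:graph}, with $n-1$ in place of $n$, to $L^g$ and the graph joining non-adjacent triangles. Use the resulting disks to define $f$ on the $D_\s$. By (ST), the disks in each $B_S$ can be chosen to carry a non-repeating Whitney tower of order $|S|-2\ge n-2$. Outside these balls, a small perturbation puts $f$ in general position and keeps non-adjacent simplices disjoint. This gives a Whitney tower $W$ of order $n-2$ on $K$.

For pairwise non-adjacent $\s_1,\dots,\s_n$, the part of $W$ with distinct labels among these triangles is a non-repeating tower in $B$, bounded by the corresponding sublink of $L^g$. By (ST), $w_n(\s_1\times\dots\times\s_n)$ is the invariant $\lambda$ of this sublink. So the two cocycles correspond under $\theta_n$.
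\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
An almost embedding induces natural maps $C_s(K,S)\to C(\R^4,S)$, hence points of all the $T_n^s(K)$. So (1) implies (2) by Proposition \ref{prop:simplicial}. Clearly (2) implies (3), and (3) is equivalent to (4) by Theorems \ref{thm:equal} and \ref{thm:converse}.

Assume (3). Proposition \ref{prop:normal} gives a diagram all of whose admissible sublinks are homotopically trivial. There are no cliques with more than $N$ vertices in the graph joining non-adjacent triangles. So Lemma \ref{lem:graph} gives disks $D_\s$ with no exceptional balls, and the resulting map $f$ is an almost embedding. Thus (1)--(4) are equivalent.

Condition (2) depends only on the space $K$, so it implies that every subdivision almost embeds. The point preimages of an almost embedding have diameter at most twice the mesh, which gives (5). Finally, (5) implies (1): take $\varepsilon$ smaller than the distance between any two non-adjacent simplices.
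\end{proof}

\section{Examples and undecidability}\label{sec:examples}

\subsection{Complexes associated with presentations}

The construction is a variant of the one in \cite{FKT}. Consider the $2$-skeleton of the simplex with vertices $1,\dots,7$. Van Kampen \cite{vK} showed that for any general position map of it to $\R^4$, the total number of intersections between non-adjacent triangles is odd. There is a map with a single double point, lying in the triangles $123$ and $456$. To see this, place these triangles around the origin in complementary planes. The other triangles on the six vertices lie in the boundary of the convex hull, and the $1$-skeleton can be coned to the vertex $7$ in the complementary ball of $S^4$.

Let $G$ be this $2$-skeleton with a small open disk removed from the interior of $123$. Let $\gamma\subset G$ be the boundary of the hole, and let $V\subset G$ be the boundary sphere of the tetrahedron $4567$. Adding an edge from $\gamma$ to the vertex $1$, inside the triangle $123$, makes $G$ a CW complex.

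Fix $2\le k\le m$ and a finite presentation $\langle\gamma_1,\dots,\gamma_m\mid w_1,w_2,\dots\rangle$ with non-empty relators. Form a graph from disjoint circles $\gamma_1,\dots,\gamma_m$ by joining each to a base vertex. Let $P$ be obtained by attaching $2$-cells to it along the based edge paths $w_q$. Finally let
\[
K=P\cup G_1\cup\dots\cup G_k,
\]
where $G_i$ is a copy of $G$ whose circle $\gamma$ is identified with $\gamma_i$. The subcomplexes $V_1,\dots,V_k,P$ are pairwise disjoint.

Let $RF_k$ be the reduced free group \cite{Mi}, the quotient of the free group on $m_1,\dots,m_k$ in which each $m_i$ commutes with its conjugates.

\begin{lemma}\label{lem:necessary}
If $T_{k+1}(K)\ne\emptyset$, there is a homomorphism $\rho\colon\pi_1P\to RF_k$ such that, for $i\le k$, $\rho(\gamma_i)\equiv m_i^{u_i}$ modulo the commutator subgroup, with $u_i$ odd.
\end{lemma}

\begin{proof}
Subdivide $K$ to a simplicial complex, and take a diagram $g$ from Proposition \ref{prop:normal} with $n=k+1$. Join two triangles in $\cG$ if they lie in different members of the list $V_1,\dots,V_k,P$. The cliques are admissible and have at most $k+1$ vertices. So Lemma \ref{lem:graph} gives a map $f\colon K\to\R^4$ under which these subcomplexes have pairwise disjoint images. Any two non-adjacent triangles have intersection number zero, since this is the linking number of their hexagons. Perturb $f$ slightly into general position.

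Extend $f|_{G_i}$ over the hole by a generic disk. The only contribution to van Kampen's count modulo $2$ is the intersection number of this disk with $f(V_i)$. Hence $u_i=\operatorname{lk}(f(\gamma_i),f(V_i))$ is odd. For $j\ne i$ we have $\operatorname{lk}(f(\gamma_i),f(V_j))=0$, because $\gamma_i$ bounds a $2$-chain in $G_i$, which is disjoint from $V_j$.

For $k$ disjoint generically immersed $2$-spheres in $S^4$, the fundamental group of the complement becomes $RF_k$, generated by meridians, when each meridian is made to commute with its conjugates. This is due to Krushkal; see \cite[Lemma 2.4]{AMY}. The map of $P$ into the complement of the $f(V_i)$ induces $\rho$.
\end{proof}

\begin{lemma}\label{lem:sufficient}
Let $\rho$ be a homomorphism from the free group on $\gamma_1,\dots,\gamma_m$ to the free group on $m_1,\dots,m_k$, with $\rho(\gamma_i)=m_i$ for $i\le k$. Suppose that for each $q$, all sublinks of $L_{\rho(w_q)}$ with at most $n$ components are homotopically trivial. Then $T_n(K)\ne\emptyset$.
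\end{lemma}

\begin{proof}
Take $k$ disjoint copies of the map with one double point, and a small ball around each double point. Removing the part of the triangle $123$ inside each ball gives an embedding of the $G_i$. Tube the balls together, away from this embedding, into one ball $B^+$. The triangles $456$ meet $B^+$ in standard disks bounded by an unlink, and $\gamma_1,\dots,\gamma_k$ are its meridians. Embed the rest of the $1$-skeleton of $P$ in the complement of the unlink in $\partial B^+$ so as to induce $\rho$.

Let $B$ be $B^+$ with a collar removed. Map a collar of the boundary of each $2$-cell of $P$ to this collar by the product of its attaching loop with the interval, and map the rest of the cell into $B$. Any two $2$-cells of $P$ are adjacent, since their closures contain the base vertex. Hence (G1) and (G2) hold for the CW complex $K$ and the ball $B$, and every admissible sublink is a sublink of some $L_{\rho(w_q)}$ or of the unlink. Now apply Corollary \ref{cor:local}, Lemma \ref{lem:glue} and Proposition \ref{prop:simplicial}.
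\end{proof}

\subsection{Every stage is needed}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Take $k=m=n-1$ and the single relator
\[
w=[\gamma_1,[\gamma_2,\dots,[\gamma_{k-1},\gamma_k]\dots]].
\]
The corresponding $n$-component link is almost trivial, so $T_{n-1}(K)\ne\emptyset$ by Lemma \ref{lem:sufficient}. Suppose $T_n(K)\neq\emptyset$, and take $\rho$ from Lemma \ref{lem:necessary}. The Magnus expansion is defined on $RF_k$ once monomials with a repeated variable are set to zero. It sends $\rho(\gamma_i)$ to $1+u_iX_i$ plus terms of higher degree. So the coefficient of $X_1\cdots X_k$ in $\rho(w)$ is $u_1\cdots u_k\ne0$. This is impossible, since $w=1$ in $\pi_1P$.
\end{proof}

\subsection{Diophantine equations}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
Let $d$ bound the degree of $F$, and put
\[
\widetilde F(x,s)=u^dF(x/u),\qquad u=1+s_1^2+s_2^2+s_3^2+s_4^2 .
\]
By the four squares theorem, a rational zero of $F$ gives an integer zero of $\widetilde F$. Conversely, a rational zero of $\widetilde F$ gives a rational zero of $F$. By naming intermediate results, rewrite $\widetilde F=0$ as a finite system of equations of the forms
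\begin{equation}\label{eq:system}
z_i=1,\qquad z_i+z_j=z_l,\qquad z_iz_j=z_l .
\end{equation}
This system has an integer solution if $F$ has a rational zero, and no rational solution otherwise.

The group $RF_2$ is the integer Heisenberg group, with infinite cyclic center generated by $\zeta=[m_1,m_2]$. If $g\equiv m_1^am_2^b$ and $g'\equiv m_1^{a'}m_2^{b'}$ modulo $\zeta$, then $[g,g']=\zeta^{ab'-a'b}$. We encode \eqref{eq:system} using Mal'cev's interpretation of arithmetic in this group \cite{Ma}. Take generators $\gamma_1,\gamma_2$, and two generators $g_i,h_i$ for each variable $z_i$. Write $c_i$ for the word $[g_i,\gamma_2]$. Impose the relations
\begin{equation}\label{eq:rel1}
[g_i,\gamma_1]=1,\qquad[h_i,\gamma_2]=1,\qquad c_i=[\gamma_1,h_i]
\end{equation}
for each variable and, for the three kinds of equations in \eqref{eq:system} respectively,
\begin{equation}\label{eq:rel2}
c_i=[\gamma_1,\gamma_2],\qquad c_ic_j=c_l,\qquad[g_i,h_j]=c_l .
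\end{equation}
Let $K_F$ be a triangulation of the complex associated with this presentation and $k=2$. It is computable from $F$.

Suppose $(z_i)$ is an integer solution. Put $\rho(\gamma_i)=m_i$, $\rho(g_i)=m_1^{z_i}$ and $\rho(h_i)=m_2^{z_i}$. Every relator $w_q$ becomes trivial in $RF_2$. So the three-component link $L_{\rho(w_q)}$ has vanishing linking numbers and triple linking number, and is homotopically trivial. By Lemma \ref{lem:sufficient} all the $T_n(K_F)$ are non-empty, and $K_F$ almost embeds by Theorem \ref{thm:complete}.

Conversely, suppose $T_3(K_F)\ne\emptyset$, and take $\rho,u_1,u_2$ from Lemma \ref{lem:necessary}. Since $u_1,u_2\neq0$, relations \eqref{eq:rel1} give $\rho(g_i)\equiv m_1^{a_i}$ and $\rho(h_i)\equiv m_2^{b_i}$ modulo $\zeta$, with $a_iu_2=u_1b_i$. Set $z_i=a_i/u_1=b_i/u_2\in\Q$. Then
\[
\rho[\gamma_1,\gamma_2]=\zeta^{u_1u_2},\qquad\rho(c_i)=\zeta^{u_1u_2z_i},\qquad\rho[g_i,h_j]=\zeta^{u_1u_2z_iz_j}.
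\]
So \eqref{eq:rel2} says that $(z_i)$ is a rational solution of \eqref{eq:system}, and $F$ has a rational zero.
\end{proof}

\section{Questions}\label{sec:questions}

\subsection{PL embeddings}
PL embeddability of $2$-complexes in $\R^4$ is NP-hard \cite{MTW}. Is it undecidable? Our argument falls short of this, because the almost embeddings of $K_F$ constructed above may have intersections between adjacent cells, and we do not know how to remove them.

\subsection{Other dimensions}
Is there an analogue of Theorem \ref{thm:complete} for $m$-complexes in $\R^d$ outside the metastable range? For $(m,d)=(2,4)$, Lemma \ref{lem:graph} shows that only families of pairwise non-adjacent simplices matter. In other dimensions one may also need configuration spaces in which only specified pairs of points are required to be distinct.

\end{document}
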